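# Circuit Lower Bounds from Extractors for Sum of Two Sources

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the problem of proving lower bounds for Boolean circuits of unrestricted depth over the full binary basis. The best published bound for a function in P is $3.1n-o(n)$ (Li and Yang, STOC 2022), and the best published average-case bound is about $2.6n$.

As our main result, we show that the sumset extractor of Chattopadhyay and Liao requires more than $4.72n$ gates, even on average. With a recent low-error sumset extractor of Li, circuits of this size have only exponentially small advantage over a random guess.

The proof follows a separator strategy from unpublished work, discussed in Section 1.2, which reaches about $4.56n$. Our new ingredient is a way of cutting cubic graphs. We place a Gaussian field on a perfect matching and cut the remaining cycles optimally. This also shows that every large bridgeless cubic graph on $h$ vertices has a bisection with at most $0.1344h$ edges. All constants come from closed formulas.

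## 1 Introduction

Almost every Boolean function needs circuits of exponential size, yet for explicit functions only small linear lower bounds are known. We work in the most general standard model.

**Definition 1.1.** A *circuit* is a directed acyclic graph with $n$ input nodes and a designated output node. Every non-input node is a *gate*, which has two incoming wires and computes an arbitrary function $\{0,1\}^2\to\{0,1\}$. Depth and fan-out are unrestricted.

Blum [Blu84] proved a lower bound of $3n-o(n)$ gates. Demenkov and Kulikov [DK11] obtained the same bound for affine dispersers. For these functions the bound was raised to $(3+\frac1{86})n-o(n)$ by Find, Golovnev, Hirsch and Kulikov [FGHK16], and to $3.1n-o(n)$ by Li and Yang [LY22]. In the average case, Chen and Kabanets [CK15] reached about $2.5n$, and Golovnev, Kulikov, Smal and Tamaki [GKST16] reached about $2.6n$. All of these proofs use gate elimination.

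In this paper the hard functions are extractors for sumset sources, a class introduced by Chattopadhyay and Li [CL16].

**Definition 1.2.** A function $f:\mathbb F_2^n\to\{0,1\}$ is a *$(k,\varepsilon)$-sumset extractor* if
$$\left|\Pr[f(\mathbf A+\mathbf B)=1]-\tfrac12\right|\le\varepsilon$$
for all independent $\mathbf A,\mathbf B$ with min-entropy at least $k$.

Chattopadhyay and Liao [CL22] gave the first explicit construction with $k=o(n)$, and asked for further uses of it. We prove the following theorem.

**Theorem 1.** *There is a constant $\delta>0$ such that the following holds for all large $n$. If $f:\mathbb F_2^n\to\{0,1\}$ is a $(\delta n,\varepsilon)$-sumset extractor, then every circuit $C$ with at most $4.72n$ gates satisfies*
$$\Pr_{x\in\mathbb F_2^n}[C(x)=f(x)]\le \tfrac12+\varepsilon+2^{2-\delta n}.$$
*In particular, the polynomial-time function of [CL22] requires more than $4.72n$ gates.*

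A low-error extractor makes the advantage exponentially small.

**Theorem 2.** *There are a constant $c>0$ and a polynomial-time computable family $f_n:\{0,1\}^n\to\{0,1\}$ such that, for all large $n$, no circuit with at most $4.72n$ gates agrees with $f_n$ on more than a $\frac12+2^{-cn}$ fraction of inputs.*

### 1.1 Bisections of Cubic Graphs

The constant $4.72$ comes from a result on graphs. A *bisection* splits the vertices into two equal parts, and its *width* is the number of edges between them.

Monien and Preis [MP06] showed that cubic graphs on $h$ vertices have bisections of width $(\frac16+o(1))h$. Lyons [Lyo17] obtained $0.1623h$ for large girth by thresholding a Gaussian wave function (see also [CGHV15]). For random cubic graphs, Lichev and Mitsche [LM23] added local improvements to this approach and proved that the minimum width lies between $0.1032h$ and $0.1399h$ with high probability. Our bound needs neither randomness nor large girth.

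**Theorem 3.** *For all large $h$, every bridgeless cubic multigraph on $h$ vertices has a bisection of width at most $0.1344h$.*

### 1.2 Closest Earlier Work

The overall strategy is not new. We recall an unpublished 2026 Lean development by S. Schlesinger, which credits a note of R. Williams. We could not consult it, so this description is from memory.

That work combines functions without large monochromatic rectangles with the cutwidth of cubic graphs to obtain $(4-o(1))n$. It then thresholds a Gaussian field on the edges, replacing $\frac16$ by $0.14035$ and reaching about $4.56n$. It may also contain average-case statements. The separator strategy and the use of Gaussian scores on edges should be credited to that work, although we assume no result from it. Earlier, Chattopadhyay and Liao [CL23] used sumset extractors in a related way against read-once branching programs.

Our contribution is the cutting procedure of Sections 6 and 7. It uses exact minimum cuts along a 2-factor, and submodularity transfers its analysis to graphs with short cycles. We also show in Section 5 that a single random cut suffices, so no linear layout is needed.

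### 1.3 Open Problems

Our bound is linear, and we fall short of $5n$. Because of the lower bound in [LM23], better bisections of cubic graphs cannot by themselves take this argument to $5.9n$. Can one go further by using the types of the gates?

Our proof uses only sumsets whose two summands occupy disjoint coordinates. Can general sumsets give a stronger bound?

## 2 Overview of Proofs

### 2.1 From Cuts to Sumset Sources

Split the nodes of a circuit into two sides and fix the values on the crossing wires. The consistent inputs form a product set, hence a sumset, and the circuit is constant on it.

A side with more inputs than outgoing wires typically keeps some entropy after this fixing. If both sides keep entropy, the circuit cannot compute a sumset extractor. The two surpluses add up to $n$ minus the size of the cut. So we want a cut with fewer than $n$ wires that shares the surplus evenly.

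### 2.2 From Circuits to Cubic Graphs

Make fan-out explicit with copy nodes, and contract the pieces attached by only one or two edges. What remains is a cubic graph with at most about $2(s-n)$ vertices, where $s$ is the number of gates.

Suppose it has a symmetric random cut, with bounded dependence, that contains $\gamma$ edges per vertex on average. Then the surplus is shared evenly by concentration, and we obtain the lower bound $s\ge(1+\frac1{2\gamma}-o(1))n$.

### 2.3 Cutting a Cubic Graph

Decompose the graph into a perfect matching and a union of cycles. Give each matching edge a label $\pm1$, the sign of a Gaussian. Each cycle then chooses sides for its vertices, paying one for each cut cycle edge and one for each vertex that disagrees with its label. The total payment bounds the size of the cut.

The optimal payment is a submodular function of the labels, so its expectation can only decrease when correlations increase. We construct a field whose correlation at distance $d$ along a cycle is at least $0.85^d$, in every graph. It therefore suffices to analyze a Gaussian Markov chain on a path, for which we get $\gamma<0.13438$.

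**Organization.** Section 3 contains preliminaries. Section 4 derives Theorems 1 and 2 from a partition lemma. Section 5 derives that lemma and Theorem 3 from a lemma on random cuts. Section 6 constructs the random cut, and Section 7 computes its cost.

## 3 Preliminaries

### 3.1 Sumset Extractors

We use the following constructions, keeping only the first output bit.

**Lemma 3.1** ([CL22, Theorem 1]). *There is a polynomial-time computable $(\log^{O(1)}n,\ n^{-\Omega(1)})$-sumset extractor.*

**Lemma 3.2** ([Li26, Theorem 1.2]). *For every constant $\delta\in(0,1]$ there is $b>0$ such that, for all large $n$, there is a polynomial-time computable $(\delta n,2^{-bn})$-sumset extractor.*

### 3.2 Wiring Graphs

The *wiring graph* $G$ of a circuit is obtained as follows. For each node with $d\ge2$ outgoing wires, distribute its value through a binary tree of $d-1$ *copy nodes*, each with one incoming and two outgoing edges.

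Then $G$ is acyclic and has maximum total degree at most $3$. Inputs, copy nodes and gates have in-degrees $0$, $1$ and $2$. Hence every connected component $K$ satisfies
$$|E(K)|-|V(K)|=\#\{\text{gates in }K\}-\#\{\text{inputs in }K\}.\tag{1}$$
Connectivity and bridges always refer to the underlying undirected multigraph.

For $U\subseteq V(G)$, let $n(U)$ be the number of inputs in $U$. Let $\mathrm{out}(U)$ and $\mathrm{in}(U)$ count the edges leaving and entering $U$, and let $\mathrm{cut}(U)$ be their sum. Define
$$\mathrm{sur}(U)=n(U)-\mathrm{out}(U),\qquad w(U)=n(U)-\tfrac12\big(\mathrm{out}(U)-\mathrm{in}(U)\big).$$
We call $\mathrm{sur}(U)$ the *surplus* of $U$. The function $w$ is additive over disjoint sets, and
$$\mathrm{sur}(U)+\mathrm{sur}(\overline U)=n-\mathrm{cut}(U),\qquad \mathrm{sur}(U)-\mathrm{sur}(\overline U)=w(U)-w(\overline U).\tag{2}$$

We also use Petersen's theorem: every bridgeless cubic multigraph has a perfect matching.

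### 3.3 Gaussian Variables

Two standard Gaussians with correlation $r$ have different signs with probability $\arccos(r)/\pi$. They are both positive with probability $\arccos(-r)/(2\pi)$.

A function $\Phi:\{\pm1\}^m\to\mathbb R$ is *submodular* if $\Phi(a\vee b)+\Phi(a\wedge b)\le\Phi(a)+\Phi(b)$ for all $a,b$. Cut functions are submodular. Minimizing a submodular function over some of its variables preserves submodularity.

We need the following standard form of Slepian's inequality [Sle62].

**Lemma 3.3.** *Let $\mathbf Y,\mathbf Y'$ be centered Gaussian vectors in $\mathbb R^m$ with unit variances, such that $\mathbb E[\mathbf Y_i\mathbf Y_j]\ge\mathbb E[\mathbf Y'_i\mathbf Y'_j]$ for all $i,j$. Then every submodular $\Phi$ satisfies $\mathbb E\,\Phi(\operatorname{sgn}\mathbf Y)\le\mathbb E\,\Phi(\operatorname{sgn}\mathbf Y')$.*

*Proof.* Extend $\Phi$ multilinearly to $[-1,1]^m$, and let $F(y)=\Phi(\tanh ty_1,\dots,\tanh ty_m)$ for $t>0$. Submodularity gives $\partial_i\partial_jF\le0$ for $i\ne j$.

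Take $\mathbf Y,\mathbf Y'$ independent and put $\mathbf Z_\theta=\sqrt\theta\,\mathbf Y+\sqrt{1-\theta}\,\mathbf Y'$. Gaussian integration by parts gives
$$\frac{d}{d\theta}\mathbb EF(\mathbf Z_\theta)=\sum_{i<j}\big(\mathbb E[\mathbf Y_i\mathbf Y_j]-\mathbb E[\mathbf Y'_i\mathbf Y'_j]\big)\,\mathbb E\,\partial_i\partial_jF(\mathbf Z_\theta)\le0 .$$
Integrate over $\theta\in[0,1]$ and let $t\to\infty$. ∎

Finally, let $\mathrm{AGM}$ denote the arithmetic–geometric mean. For $0<r,t<1$ we use Gauss's formula and the bounds given by the first two steps of the iteration:
$$\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{|1-re^{i\theta}|}=\frac1{\mathrm{AGM}(1,\sqrt{1-r^2})},\qquad \sqrt t\le\mathrm{AGM}(1,t)\le\frac{(1+\sqrt t)^2}{4}.\tag{3}$$

## 4 Lower Bounds for Sumset Extractors

In this section we prove Theorems 1 and 2 from two lemmas.

**Lemma 4.1** (main lemma). *There is $\delta>0$ such that, for all large $n$, the wiring graph of every circuit with at most $4.72n$ gates has a vertex set $U$ with $\mathrm{sur}(U)\ge2\delta n$ and $\mathrm{sur}(\overline U)\ge2\delta n$.*

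**Lemma 4.2.** *Let $f$ be a $(k,\varepsilon)$-sumset extractor. For every circuit $C$ and every vertex set $U$ of its wiring graph,*
$$\Pr_x[C(x)=f(x)]\le\tfrac12+\varepsilon+2^{k+1-\mathrm{sur}(U)}+2^{k+1-\mathrm{sur}(\overline U)}.$$

*Proof of Theorems 1 and 2.* Apply Lemma 4.2 with $k=\delta n$ to the set from Lemma 4.1. This gives the inequality in Theorem 1. For the extractor of Lemma 3.1 its right-hand side is $\frac12+o(1)$. For the extractor of Lemma 3.2 it is $\frac12+2^{-\Omega(n)}$. ∎

*Proof of Lemma 4.2.* Write $x=(y,z)$, where $y$ consists of the inputs in $U$. The *transcript* of $x$ is a pair $(\alpha,\beta)$. Here $\alpha$ lists the values on the edges leaving $U$, and $\beta$ lists the values on the edges leaving $\overline U$. We append the output bit to the list of the side that contains the output node.

Given $y$ and any proposed $\beta$, we can evaluate the nodes of $U$ in topological order and obtain a list $a(y,\beta)$. Define $b(z,\alpha)$ in the same way for $\overline U$. Let
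$$Y_{\alpha\beta}=\{y:a(y,\beta)=\alpha\},\qquad Z_{\alpha\beta}=\{z:b(z,\alpha)=\beta\}.$$

We claim that the inputs with transcript $(\alpha,\beta)$ are exactly $Y_{\alpha\beta}\times Z_{\alpha\beta}$. One inclusion is immediate. For the other, the two evaluations together give an assignment that is consistent at every node of $G$. Since $G$ is acyclic, this assignment is the true computation.

Suppose both sets have size at least $2^k$. The uniform distribution on their product is $(\mathbf y,0)+(0,\mathbf z)$, a sum of two independent sources of min-entropy at least $k$. The circuit is constant on this product, so it agrees with $f$ on at most a $\frac12+\varepsilon$ fraction of it.

It remains to count the other inputs. For fixed $\alpha$, the sets $Z_{\alpha\beta}$ are disjoint as $\beta$ varies. Therefore
$$\sum_{\alpha,\beta:\ |Y_{\alpha\beta}|<2^k}|Y_{\alpha\beta}|\,|Z_{\alpha\beta}|\le2^k\cdot2^{\mathrm{out}(U)+1}\cdot2^{n-n(U)}=2^{n}\cdot2^{k+1-\mathrm{sur}(U)}.$$
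The products with $|Z_{\alpha\beta}|<2^k$ are bounded symmetrically. ∎

## 5 Partitioning a Small Circuit

Lemma 4.1 and Theorem 3 both follow from the next lemma, which we prove in Section 6.

**Lemma 5.1.** *There is a constant $\Delta$ such that every bridgeless cubic multigraph $H$ on $h$ vertices has random signs $(\boldsymbol\sigma_u)_{u\in V(H)}$ with the following properties.*

- *$\mathbb E\boldsymbol\sigma_u=0$ for every $u$.*
- *For every $u$, at most $\Delta$ vertices $v$ (including $u$) have $\mathbb E[\boldsymbol\sigma_u\boldsymbol\sigma_v]\neq0$.*
- *The expected number of edges whose ends have different signs is at most $0.13439h$.*

The first two properties imply that, for all real weights $w_u$,
$$\mathbb E\Big(\sum_uw_u\boldsymbol\sigma_u\Big)^2\le\Delta\sum_uw_u^2.\tag{4}$$

*Proof of Theorem 3.* By Markov's inequality, the cut has at most $0.134395h$ edges with probability bounded below by a positive constant. By (4), $|\sum_u\boldsymbol\sigma_u|\le h^{2/3}$ with probability $1-o(1)$. Take an outcome with both properties, and move at most $h^{2/3}$ vertices to equalize the sides. ∎

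*Proof of Lemma 4.1.* Let $\eta\le10^{-4}$ be a positive constant, chosen below. Call a set $X\subseteq V(G)$ *thin* if $\mathrm{cut}(X)\le3$, and *light* if $n(X)<\eta n$.

If some thin $X$ has $\eta n\le n(X)\le(1-\eta)n$, then $X$ and $\overline X$ both have surplus at least $\eta n-3$, and we are done. So assume that no such set exists. This has the following consequence.

(∗) *If $X\subseteq X'$, where $X$ is light, $X'$ is thin, and $n(X'\setminus X)\le n/2$, then $X'$ is light.*

**Step 1: finding a cubic graph.** Contract the 2-edge-connected components of $G$ to get a forest, and weight its nodes by their numbers of inputs. A weighted centroid of the heaviest tree gives a 2-edge-connected component $B$ such that every connected component of $G-V(B)$ has at most $n/2$ inputs.

Each of these components is joined to $B$ by at most one edge, so it is light by (∗). Let $Z$ be the union of those not joined to $B$. Adding them one at a time and using (∗) shows that $Z$ is light.

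For $v\in V(B)$, let $X_v$ consist of $v$ and the components joined to $v$. Then $n(X_v)\le1+3\eta n\le n/2$.

Suppose $B$ were a single vertex or a cycle. Start from $Z$ and add the sets $X_v$ in cyclic order. Every set along the way is thin, so (∗) would make $V(G)$ light, which is false.

Hence $B$ is a subdivision of a bridgeless cubic multigraph $H$. It has no loops, since a loop at a vertex of degree $3$ forces a bridge. Let $h=|V(H)|$, and let $K$ be the connected component of $G$ containing $B$. Its vertex set is $V(G)\setminus Z$, so (1) gives
$$\frac h2=|E(B)|-|V(B)|\le|E(K)|-|V(K)|\le4.72n-(1-\eta)n .$$
Thus $h\le7.4402n$.

**Step 2: grouping the nodes.** Each edge of $H$ corresponds to a path in $B$. Assign the sets $X_v$ of the interior vertices of this path to one of its two ends. For $u\in V(H)$, let $S_u$ consist of $u$ and everything assigned to $u$.

We can build $S_u$ from $\{u\}$ by adding the sets $X_v$ in order along the paths. Every set along the way has exactly three boundary edges, so $S_u$ is light by (∗).

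Add $Z$ to one of the sets $S_u$. These sets now partition $V(G)$, and the edges between them are exactly the edges of $H$. The weights $w_u=w(S_u)$ satisfy $|w_u|\le n(S_u)+\frac32$. So for large $n$,
$$\max_u|w_u|\le3\eta n,\qquad\sum_u|w_u|\le n+\tfrac32h\le13n.$$

**Step 3: cutting.** Take $\boldsymbol\sigma$ from Lemma 5.1, and let $\mathbf U$ be the union of the sets $S_u$ with $\boldsymbol\sigma_u=1$. Then
$$\mathbb E\,\mathrm{cut}(\mathbf U)\le0.13439\cdot7.4402\,n<0.9999n.$$
By Markov's inequality, $\mathrm{cut}(\mathbf U)<0.99995n$ with probability greater than $5\cdot10^{-5}$.

Next, $w(\mathbf U)-w(\overline{\mathbf U})=\sum_uw_u\boldsymbol\sigma_u$, and by (4) this has second moment at most $39\Delta\eta n^2$. Choose $\eta$ so small that its absolute value is below $10^{-5}n$ with probability at least $1-5\cdot10^{-5}$.

Some outcome satisfies both events. By (2), both sides then have surplus at least $2\cdot10^{-5}n$. The lemma follows with $\delta=\min(\eta/4,10^{-5})$. ∎

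## 6 Random Cuts in Cubic Graphs

In this section we prove Lemma 5.1. Set $\rho=0.85$.

Fix a perfect matching $M$ of $H$. For a vertex $u$, let $e(u)$ be its matching edge and let $\iota u$ be its partner. The remaining edges form disjoint cycles. Orient these cycles, and let $Tu$ be the successor of $u$.

For $\lambda\in\{\pm1\}^m$, define the *path cost*
$$\Phi_m(\lambda)=\min_{\sigma\in\{\pm1\}^m}\Big(\sum_{i=1}^{m-1}\mathbf 1[\sigma_i\ne\sigma_{i+1}]+\sum_{i=1}^m\mathbf 1[\sigma_i\ne\lambda_i]\Big).$$
The expression in parentheses is a cut function of $(\sigma,\lambda)$, so $\Phi_m$ is submodular.

We need two lemmas. The first is proved at the end of this section, and the second in Section 7.

**Lemma 6.1.** *For every $L$ there is $D$, independent of $H$, for which the following holds. Let $(\boldsymbol\xi_z)_{z\in V(H)}$ be independent standard Gaussians. There are variables $(\mathbf Y_e)_{e\in M}$ of unit variance such that $\mathbf Y_e$ is a linear combination of the $\boldsymbol\xi_z$ with $z$ within distance $D$ of $e$, and*
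$$\mathbb E[\mathbf Y_{e(u)}\mathbf Y_{e(T^du)}]\ge\rho^d\qquad\text{for all }u\text{ and }1\le d<2L.$$

**Lemma 6.2.** *There is a constant $C_0$ such that, for every $m$, the centered Gaussian vector $\mathbf Y'\in\mathbb R^m$ with covariances $\rho^{|i-j|}$ satisfies $\mathbb E\,\Phi_m(\operatorname{sgn}\mathbf Y')\le0.13438m+C_0$.*

*Proof of Lemma 5.1.* Choose $L\ge10^5(C_0+1)$ and take the field from Lemma 6.1. Give each vertex $u$ the label $\boldsymbol\lambda_u=\operatorname{sgn}\mathbf Y_{e(u)}$. By Lemmas 3.3, 6.1 and 6.2, for every $u$ and every $m<2L$,
$$\mathbb E\,\Phi_m(\boldsymbol\lambda_u,\boldsymbol\lambda_{Tu},\dots,\boldsymbol\lambda_{T^{m-1}u})\le0.13438m+C_0.\tag{5}$$
This holds even if the sequence winds around a cycle several times.

Divide the cycles into *pieces*. A cycle of length less than $L$ is a single piece. Any other cycle is broken into paths with between $L$ and $2L-1$ vertices. The *cost* of a sign assignment on a piece is the number of its cut edges plus the number of its vertices $u$ with $\sigma_u\ne\boldsymbol\lambda_u$.

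On each piece, independently given the labels, choose $\boldsymbol\sigma$ uniformly among the assignments of minimum cost.

Negating the field does not change its distribution, and it negates the set of optimal assignments. So $\mathbb E\boldsymbol\sigma_u=0$. Signs at distance more than $2D+4L+2$ depend on disjoint sets of independent variables. Since the degree is $3$, the second property follows.

Now we bound the cut. The two ends of a matching edge have the same label, so this edge is cut only if an end disagrees with its label. Hence the cut is at most the total cost of the pieces, plus one for each path piece. By (5), a path piece with $m$ vertices contributes at most $0.13438m+C_0+1\le0.13439m$ in expectation.

Consider a cycle piece of length $\ell<L$. Let $r=\lceil L/\ell\rceil$ and $m=r\ell$, so that $L\le m<2L$. Wind a path with $m$ vertices $r$ times around the cycle, and take an optimal assignment of this path. Closing the path into a cycle adds at most $1$ to its cost.

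For a vertex $u$ of the piece, let $p_u$ be the fraction of its $r$ copies with sign $+1$. Pick $\theta$ uniformly in $[0,1]$ and give $u$ the sign $+1$ exactly when $p_u>\theta$. Then:

- The edge from $u$ to $Tu$ is cut with probability $|p_u-p_{Tu}|$, which is at most the fraction of its copies that are cut.
- The vertex $u$ disagrees with its label with probability equal to the fraction of its copies that disagree.

So the minimum cost of the piece is at most $(\Phi_m+1)/r$. By (5), its expectation is at most $0.13439\ell$. Summing over all pieces proves the third property. ∎

*Proof of Lemma 6.1.* We first construct a distribution on $\mathbb Z$, and then use it to run a random walk on $H$.

**Step 1: a distribution on $\mathbb Z$.** We claim that there is a finitely supported probability distribution $p$ on $\mathbb Z$ with
$$p(0)=\tfrac12,\qquad A(d):=\sum_j\sqrt{p(j)p(j-d)}>\rho^d\quad(1\le d<2L).\tag{6}$$

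For $0<r<1$, let $v_r(j)$ be the Fourier coefficients of
$$|1-re^{i\theta}|^{-1}=(1-re^{i\theta})^{-1/2}(1-re^{-i\theta})^{-1/2}.$$
They are symmetric in $j$, and the binomial series shows that they are nonnegative. The square of this function is $(1-r^2)^{-1}\sum_dr^{|d|}e^{id\theta}$. Therefore $p_r(j)=(1-r^2)v_r(j)^2$ is a probability distribution, and
$$\sum_j\sqrt{p_r(j)p_r(j-d)}=r^{|d|}.$$

By (3), $p_r(0)=(1-r^2)/\mathrm{AGM}(1,\sqrt{1-r^2})^2$. At $r=0.85$, the upper bound in (3) shows that the mean is less than $0.7446$, so
$$p_{0.85}(0)>0.2775/0.7446^2>\tfrac12.$$
The lower bound in (3) gives $p_r(0)\le\sqrt{1-r^2}$, which tends to $0$ as $r\to1$. By continuity, $p_r(0)=\frac12$ for some $r>\rho$.

Restrict this $p_r$ to $[-J,J]$, and rescale its values away from $0$ to have total mass $\frac12$. For large $J$, the resulting distribution satisfies (6).

**Step 2: a random walk.** Define a Markov chain $P$ on $V(H)$ as follows. From $u$, choose $j\ne0$ with probability $2p(j)$ and move to $\iota T^ju$. For an integer $R$, let $\nu_u$ be the distribution of the chain started at $u$, after a number of steps chosen uniformly from $\{0,\dots,R-1\}$. A telescoping sum gives
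$$\Big\|\nu_u-\sum_{j\ne0}2p(j)\,\nu_{\iota T^ju}\Big\|_1\le\frac2R.\tag{7}$$

For $e=\{u,\iota u\}\in M$, define
$$\mu_e=\tfrac12(\nu_u+\nu_{\iota u}),\qquad\mathbf Y_e=\sum_z\sqrt{\mu_e(z)}\,\boldsymbol\xi_z.$$
This variable has unit variance, and it involves only vertices within distance $D=(J+1)R$ of $e$.

**Step 3: the correlations.** Put $\mu'_u=\sum_jp(j)\,\nu_{\iota T^ju}$. Since $p(0)=\frac12$, inequality (7) gives $\|\mu_{e(u)}-\mu'_u\|_1\le1/R$. Because $(\sqrt a-\sqrt b)^2\le|a-b|$, the unit vectors $\sqrt{\mu_{e(u)}}$ and $\sqrt{\mu'_u}$ are at Euclidean distance at most $R^{-1/2}$.

Also $\mu'_{T^du}=\sum_jp(j-d)\,\nu_{\iota T^ju}$. Applying Cauchy–Schwarz at each vertex $z$, we get
$$\sum_z\sqrt{\mu'_u(z)\,\mu'_{T^du}(z)}\ge\sum_z\sum_j\sqrt{p(j)p(j-d)}\;\nu_{\iota T^ju}(z)=A(d).$$
Hence $\mathbb E[\mathbf Y_{e(u)}\mathbf Y_{e(T^du)}]\ge A(d)-2R^{-1/2}$. By (6), this is at least $\rho^d$ for all $1\le d<2L$ once $R$ is large enough in terms of $L$. ∎

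## 7 The Cost of a Path

In this section we prove Lemma 6.2. First we bound the path cost by counting sign changes.

**Lemma 7.1.** *For $\lambda\in\{\pm1\}^m$, let $N_j$ be the number of indices $i\le m-j$ for which $\lambda_i,\lambda_{i+1},\dots,\lambda_{i+j}$ alternate in sign. Then $\Phi_m(\lambda)\le\sum_{j\ge1}(-1)^{j-1}N_j$.*

*Proof.* Partition the positions into maximal alternating intervals. Adjacent positions in different intervals have equal labels.

Consider an interval $i,\dots,i+t$. Start from $\sigma=\lambda$, and flip the interior positions whose distance from $i$ is odd. This makes $\lfloor t/2\rfloor$ flips and leaves the two endpoints unchanged. One cut edge remains if $t$ is odd, and none if $t$ is even. So the interval costs
$$\lceil t/2\rceil=\sum_{j=1}^t(-1)^{j-1}(t-j+1).$$
It contributes exactly $t-j+1$ to $N_j$ for each $j\le t$. Summing over the intervals proves the lemma. ∎

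*Proof of Lemma 6.2.* The vector $\mathbf Y'$ is a segment of a stationary Gaussian Markov chain. Let $P_j$ be the probability that $j+1$ consecutive terms of this chain alternate in sign. Put $\theta_1=\arccos\rho$ and $\theta_2=\arccos\rho^2$.

We have $P_1=\theta_1/\pi$. Terms at distance two differ in sign exactly when precisely one of the two steps between them changes sign. So $\theta_2/\pi=2P_1-2P_2$, which gives
$$P_1-P_2=\frac{\theta_2}{2\pi},\qquad P_2=\frac{2\theta_1-\theta_2}{2\pi}.\tag{8}$$

To control the remaining $P_j$, negate every second term. This gives a Gaussian Markov chain with one-step correlation $-\rho$, and $P_j$ is twice the probability that $j+1$ consecutive terms of the new chain are positive.

Let $\varphi(x)$ be the standard Gaussian density, and let $\varphi(x,y)$ be the bivariate density with correlation $-\rho$. Let $\mathcal K$ be the self-adjoint operator on $L^2(0,\infty)$ with kernel
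$$\mathcal K(x,y)=\frac{\varphi(x,y)}{\sqrt{\varphi(x)\varphi(y)}}=\frac1{\sqrt{2\pi(1-\rho^2)}}\exp\!\Big(-\frac{(1+\rho^2)(x^2+y^2)+4\rho xy}{4(1-\rho^2)}\Big).$$
Let $\psi=\sqrt{2\varphi}$, a unit vector in $L^2(0,\infty)$. The Markov property gives $P_j=\langle\psi,\mathcal K^j\psi\rangle$.

On $\mathbb R^2$, the function $(1-\rho^2)\mathcal K(x,y)^2$ is a centered Gaussian probability density with correlation $-2\rho/(1+\rho^2)$. Integrating it over the positive quadrant gives the Hilbert–Schmidt norm:
$$\|\mathcal K\|_{\mathrm{HS}}^2=\frac{\arccos\frac{2\rho}{1+\rho^2}}{2\pi(1-\rho^2)}=\frac{\arctan\frac{1-\rho}{1+\rho}}{\pi(1-\rho^2)}\le\frac1{\pi(1+\rho)^2}.$$
Thus the spectrum of $\mathcal K$ lies in $[-\tau,\tau]$, where $\tau=1/(\sqrt\pi(1+\rho))<1$. In particular $P_j\le\tau^j$.

On this interval we have $t^3/(1+t)\le\kappa t^2$, where $\kappa=\tau/(1+\tau)$. By the spectral theorem,
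$$\sum_{j\ge3}(-1)^{j-1}P_j=\big\langle\psi,\mathcal K^3(I+\mathcal K)^{-1}\psi\big\rangle\le\kappa P_2.$$
Together with (8), this gives
$$\gamma:=\sum_{j\ge1}(-1)^{j-1}P_j\le\frac{(1-\kappa)\theta_2+2\kappa\theta_1}{2\pi}.$$

The right-hand side increases with $\theta_1$, $\theta_2$ and $\kappa$. For $\rho=0.85$ we have $\theta_1<0.55482$, $\theta_2<0.76339$ and $\kappa<0.2337$. Therefore
$$\gamma<\frac{0.84431}{2\pi}<0.13438.$$

Finally, $\mathbb EN_j=\max(m-j,0)\,P_j$, which differs from $mP_j$ by at most $j\tau^j$. By Lemma 7.1,
$$\mathbb E\,\Phi_m(\operatorname{sgn}\mathbf Y')\le\gamma m+\sum_{j\ge1}j\tau^j.$$
The last sum is an absolute constant, which we take as $C_0$. ∎
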